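\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}

\begin{document}

\title{The triple correlation of almost every quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\alpha n^2+\beta n$ has Poissonian triple correlation modulo one for almost every $(\alpha,\beta)$. The limit is taken at the scale of the mean spacing and along the full sequence of integers $N$. The theorem remains true after adding any fixed real sequence, so it covers almost every polynomial of each degree $d\ge 2$. It also holds along the primes. Consequences include the Poisson value for the third moment of the number of points in a random short interval, and the correct asymptotic for the proportion of small gaps. The main tool is a large sieve inequality whose coefficients vary with the modulus.
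\end{abstract}
\maketitle

\section{The Triple Correlation Theorem}

Let $(\theta_n)_{n\ge1}$ be a sequence of real numbers. For $f:\R^2\to\R$ define
$$R_3(f,N)=\frac1N\sum_{\substack{n_1,n_2,n_3\le N\\ \text{distinct}}}\ \sum_{m\in\Z^2}f\big(N(\theta_{n_1}-\theta_{n_3}+m_1),\,N(\theta_{n_2}-\theta_{n_3}+m_2)\big).$$
The sequence has \emph{Poissonian triple correlation} if $R_3(1_I,N)\to|I|$ as $N\to\infty$ for every rectangle $I\subset\R^2$. This is the almost sure behavior of independent uniform points on $\T=\R/\Z$. The correlation $R_k$ of order $k$ is defined in the same way with $k$ indices.

We write $e(t)=e^{2\pi it}$, and $A\lesssim B$ means $A\le CB$. The constant may depend on a test function, but never on $N$ or on the sequence $(c_n)$ below.

It is an open question whether the values of a generic nonlinear polynomial have Poisson statistics modulo one, see \cite{RS}, \cite{MY}. For quadratic polynomials this is an instance of the conjecture of Berry and Tabor \cite{BT}. Our main result answers the question for the correlation of order three.

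\begin{theorem}\label{main}
Let $(c_n)$ be any real sequence and let $\theta_n=\alpha n^2+\beta n+c_n$. Then $(\theta_n)$ has Poissonian triple correlation for almost every $(\alpha,\beta)\in\T^2$. Moreover, for each Schwartz function $f$ and each $N\ge3$
\begin{equation}\label{rate}
\int_{\T^2}\Big|R_3(f,N)-\int_{\R^2}f\Big|\,d\alpha\,d\beta\lesssim\Big(\frac{\log\log N}{\log N}\Big)^2.
\end{equation}
\end{theorem}

Rudnick and Sarnak \cite{RS} proved in 1998 that $\alpha n^d$, $d\ge2$, has Poissonian pair correlation for almost every $\alpha$. In the quadratic case, Diophantine conditions on the coefficients were studied in \cite{HB} and \cite{MY}. Hille \cite{Hi} has recently obtained the pair correlation of $\alpha n^2$ for all irrational $\alpha$ with irrationality exponent less than three.

Much less is known beyond order two. Rudnick, Sarnak and Zaharescu \cite{RSZ} treated all correlations of $\alpha n^2$, but for a set of $\alpha$ of measure zero and along a subsequence of $N$. For almost every $\alpha$, Technau and Walker \cite{TW} evaluated the triple correlation in windows that exceed the mean spacing by a factor $N^{1/4+\epsilon}$, and Lutsko \cite{Lu} obtained long range results for higher orders. At the scale of the mean spacing, Lutsko, Rome and Technau \cite{LRT} handled $\alpha n^d$ when $d$ is large in terms of the order. We also mention the theorem in \cite{RZ} on lacunary sequences and the averaged triple correlation for flat tori in \cite{ABR}. We know of no earlier almost everywhere result at the mean spacing for a correlation of order greater than two of a quadratic sequence.

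The case $\beta=0$ and the correlations of order $k\ge4$ are not covered by our argument. In both cases the second moment diverges, an obstruction noted in \cite{RS}. Indeed, let $c_n=0$. If $|\alpha|\le N^{-3}$ and $|\beta|\le N^{-2}$, then all $N$ points lie within $2/N$ of the origin, and $R_k$ has size $N^{k-1}$. This contributes $N^{2k-7}$ to the second moment over $(\alpha,\beta)$, and $N^{2k-5}$ to the second moment over $\alpha$ when $\beta=0$.

The second moment of $R_3$ is governed by the system
\begin{equation}\label{system}
\sum_{i=1}^3a_i=\sum_{i=1}^3a_i'=0,\qquad \sum_{i=1}^3a_in_i^j=\sum_{i=1}^3a_i'{n_i'}^j\quad(j=1,2),
\end{equation}
where all variables are $O(N)$, the vectors $a,a'$ are nonzero, and each of the triples $n,n'$ has distinct entries. One needs $o(N^6)$ solutions. Eliminating variables and counting divisors, in the manner of Vaughan and Wooley \cite{VW}, gives $N^6(\log N)^C$ and so just fails. This bound is recorded in Section \ref{s:div}.

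We gain a power of $P$ for those triples in which $n_1-n_2$ has a prime factor $p$ of size $P$. The elimination discards a congruence modulo $n_1-n_2$, and we restore the part of it modulo $p$. Treating the primes one at a time would cancel the resulting gain. In Section \ref{s:sieve} we show that different primes are almost orthogonal, and in Section \ref{s:energy} we deduce the improved count. The remaining triples are so rare that a first moment estimate disposes of them, with an error that is summable over a sufficiently dense sequence of scales. This is done in Section \ref{s:proof}.

The use of a small prime factor, together with orthogonality between primes, is borrowed from multiplicative number theory, see \cite{Ka}, \cite{BSZ} and \cite{MR}. Section \ref{s:sieve} starts from Gallagher's proof of the large sieve \cite{Ga}. Extra cancellation from the sum over moduli is also the theme of \cite{CIS}, where the method is different.

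The proof is flexible enough to apply to sparser sequences. Let $p_n$ denote the $n$th prime.

\begin{theorem}\label{primes}
Theorem \ref{main} also holds for $\theta_n=\alpha p_n^2+\beta p_n+c_n$.
\end{theorem}

This is proved in the last section.

\section{First applications}

\subsection{Polynomials and the boxed oscillator}

Take $c_n=\alpha_3n^3+\ldots+\alpha_dn^d$ in Theorem \ref{main} and apply Fubini's theorem.

\begin{corollary}
For each $d\ge2$, almost every real polynomial of degree $d$ has Poissonian triple correlation.
\end{corollary}

The constant term plays no role, and the map $(\alpha,\beta)\mapsto(\alpha,-2\alpha\beta)$ is a diffeomorphism of $\{\alpha\ne0\}$. Thus the same conclusion holds for $\alpha(n-\beta)^2$, for almost every $(\alpha,\beta)$. This sequence describes the energy levels $m+\alpha(n-\beta)^2$ of a boxed oscillator with quasi-periodic boundary conditions.

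\subsection{Points in short intervals}

In the rest of this section $\theta_n$ is as in Theorem \ref{main}. We will use the fact that its pair correlation is Poissonian for almost every $(\alpha,\beta)$. The argument of \cite{RS} applies as follows. For a Schwartz function $g$ on $\R$, Poisson summation gives
$$R_2(g,N)=N^{-2}\sum_{a\in\Z}\widehat g(a/N)\sum_{n_1\ne n_2}e\big(a(\theta_{n_1}-\theta_{n_2})\big).$$
A term with $a\ne0$ has frequency $u=a(n_1-n_2)$ in $\beta$ and $u(n_1+n_2)$ in $\alpha$. It shares this pair of frequencies with $O_\epsilon(|u|^\epsilon)$ terms. The variance is therefore $O_\epsilon(N^{-1+\epsilon})$, and almost everywhere convergence follows as at the end of Section \ref{s:proof}.

For $s>0$ let $W_{s,N}(y)$ be the number of $n\le N$ with $\theta_n\in[y,y+s/N]+\Z$.

\begin{corollary}
For almost every $(\alpha,\beta)$ and every $s>0$
$$\lim_{N\to\infty}\int_0^1W_{s,N}(y)^3\,dy=s^3+3s^2+s.$$
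\end{corollary}

\begin{proof}
Write $W=W_{s,N}$ and let $f(y_1,y_2)$ be the measure of the set of $t$ with $0,y_1,y_2\in[t,t+s]$. This function is continuous, has compact support, and has integral $s^3$. For $N>s$ we have $\int W(W-1)(W-2)=R_3(f,N)$, which tends to $s^3$. Similarly $\int W(W-1)\to s^2$, while $\int W=s$.
\end{proof}

This is the third moment of a Poisson variable with mean $s$. The corresponding result for $\alpha n^2$ in \cite{TW} requires $s>N^{1/4+\epsilon}$.

\subsection{Small gaps}

For almost every $(\alpha,\beta)$ the points $\theta_1,\ldots,\theta_N$ are distinct in $\T$ and cut it into $N$ arcs. Let $G_N(s)$ be the proportion of these arcs with length at most $s/N$.

\begin{corollary}
For almost every $(\alpha,\beta)$ and every $s>0$
$$\frac{s}{1+s}\le\liminf_{N\to\infty}G_N(s)\le\limsup_{N\to\infty}G_N(s)\le s.$$
\end{corollary}

\begin{proof}
Let $V_n$ count the indices $m\le N$, $m\ne n$, with $\theta_m-\theta_n\in[0,s/N]+\Z$. Then $G_N(s)$ is the proportion of $n\le N$ with $V_n\ge1$. The averages of $V_n$ and $V_n(V_n-1)$ tend to $s$ and $s^2$. Markov's inequality gives the upper bound and Cauchy--Schwarz gives the lower bound.
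\end{proof}

Both bounds agree with the conjectured value $1-e^{-s}$ up to $O(s^2)$.

\section{Energies and divisor sums}\label{s:div}

In Sections \ref{s:div}--\ref{s:energy}, $X$ is a large integer and $A\lessapprox B$ means $A\lesssim(\log X)^CB$ for an absolute constant $C$. We denote by $\tau(n)$ the number of positive divisors of $n\ne0$, and we set $\tau(0)=0$. Greatest common divisors are written $(m,n)$, and $\|t\|$ is the distance from $t$ to $\Z$. We freely use $\sum_{n\le y}\tau(n)^k\lesssim y(\log 2y)^{2^k}$ and the inequality $(d,n)\le\sum_{g|d,\ g|n}g$.

Let $\Omega=\Omega(X)$ be the set of pairs $(a,n)\in\Z^3\times\Z^3$ such that
$$a\ne0,\quad |a_i|\le X,\quad a_1+a_2+a_3=0,\quad 1\le n_i\le X,\quad n_1,n_2,n_3\text{ distinct}.$$
To each such pair we attach
$$u=\sum_ia_in_i,\qquad w=\sum_ia_in_i^2,\qquad h_1=n_1-n_3,\qquad h_2=n_2-n_3.$$
We have
\begin{equation}\label{ident}
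u=a_1h_1+a_2h_2,\qquad w=a_3h_1h_2+u(n_1+n_2).
\end{equation}
The second identity comes from expanding $\sum_ia_i(n_i-n_1)(n_i-n_2)$. The first one can be rewritten as
\begin{equation}\label{cong}
u+a_3h_1=-a_2(h_1-h_2).
\end{equation}
In particular $u,a_3,h_1,h_2$ determine $a_1$ and $a_2$. We call $(a_1,a_2,h_1,h_2)$ the \emph{shape} of $(a,n)$. A pair is determined by its shape and by $n_3$.

For $D\subset\Omega$ let $\nu_D(u,w)$ be the number of elements of $D$ with given $u$ and $w$. Define the energy
$$\E(D)=\sum_{u,w}\nu_D(u,w)^2.$$
It counts the solutions of \eqref{system} in $D\times D$. Note that $\E^{1/2}$ is subadditive.

\begin{lemma}\label{div}
Fix $k\ge1$ and put $u=a_1h_1+a_2h_2$, $a_3=-a_1-a_2$. With the outer sums taken over $(a_1,a_2,h_1,h_2)\in\Z^4\cap[-X,X]^4$, we have
$$\sum\tau(u)^k\lessapprox X^4,\qquad\sum\ \sum_{|y|\le2X}\tau(a_3h_1h_2+uy)^k\lessapprox X^5.$$
\end{lemma}

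\begin{proof}
We use Landreau's inequality \cite{La}: there is $C=C(k)$ such that for $n\ge1$
$$\tau(n)^k\lesssim\sum_{d|n,\ d\le n^{1/3}}\tau(d)^C.$$
Our integers are $O(X^3)$, so only $d\lesssim X$ occur. For such $d$, and for fixed $a_2,h_1,h_2$, there are $O(X(d,h_1)/d)$ values of $a_1$ with $d|u$. Hence $d|u$ for $O(X^4\tau(d)/d)$ quadruples. This proves the first bound, and it also gives $\sum(d,u)\lesssim X^4\tau(d)^2$. For a fixed quadruple there are $O(X(d,u)/d)$ values of $y$ with $d|a_3h_1h_2+uy$. The second bound follows.
\end{proof}

The next estimate allows us to discard small subsets of $\Omega$.

\begin{lemma}\label{crude}
For each $D\subset\Omega$ we have $\E(D)\lessapprox|D|^{1/2}X^{7/2}$.
\end{lemma}

\begin{proof}
We first show that
$$\nu_\Omega(u,w)\lesssim\sum_{s=2}^{2X}\tau(w-us)^2+X\tau(u).$$
If $a_3\ne0$, fix $s=n_1+n_2$. By \eqref{ident} there are $O(\tau(w-us)^2)$ choices for $(a_3,h_1,h_2)$, and each of them determines $(a,n)$. If $a_3=0$, then $u=a_1(n_1-n_2)\ne0$ and $w=u(n_1+n_2)$. In this case $(a,n)$ is determined by $n_3$ and by the divisor $a_1$ of $u$.

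Now square, apply Cauchy--Schwarz in $s$, and sum over $\Omega$. By \eqref{ident} we have $w-us=a_3h_1h_2+uy$ with $y=n_1+n_2-s$, so Lemma \ref{div} gives
$$\sum_{(a,n)\in\Omega}\nu_\Omega(u,w)^2\lessapprox X^7.$$
Since $\E(D)\le\sum_{(a,n)\in D}\nu_\Omega(u,w)$, one more application of Cauchy--Schwarz finishes the proof.
\end{proof}

\section{A large sieve with varying coefficients}\label{s:sieve}

Let $2\le P\le X^{1/4}$, let $\cP$ be the set of primes in $(P,2P]$, and put
$$K=P^{1/5}.$$
For $p\in\cP$ and an integer $v$ not divisible by $p$ define
$$\cT_{p,v}=\{(a,h,h')\in\Z^3\cap[-X,X]^3:\ h\equiv h',\ \ ah\equiv-v\pmod p\}.$$
If $p|v$ we set $\cT_{p,v}=\emptyset$. Note that $p\nmid ahh'$ on $\cT_{p,v}$. Let
$$S_{p,v}(\omega)=\sum_{(a,h,h')\in\cT_{p,v}}e(ahh'\omega),\qquad S_u=\sum_{p\in\cP}S_{p,u}.$$

\begin{proposition}\label{sieve}
We have
$$\sum_{1\le u\le2X^2}\ \sum_{\substack{j\bmod u\\ u/(u,j)>X/K}}|S_u(j/u)|^2\lessapprox\frac{X^7}{K}.$$
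\end{proposition}

The proof rests on the fact that the fractions $j/u$ near a given point have denominators that run through long arithmetic progressions. Along such a progression, the residues of $u$ modulo different primes are almost independent. The primes that divide the common difference need separate treatment.

We begin with two lemmas. Both hold as well when each term of $S_{p,v}$ is multiplied by the weight $ahh'/X^3$.

\begin{lemma}\label{L2}
For each $p\in\cP$
$$\int_0^1\Big(\sum_{v\bmod p}|S_{p,v}|^2+\Big|\sum_{v\bmod p}S_{p,v}\Big|^2\Big)\lessapprox\frac{X^3}{p}.$$
\end{lemma}

\begin{proof}
The sets $\cT_{p,v}$, $v\bmod p$, are disjoint. By Parseval's identity the left hand side is at most twice the number of pairs of triples in their union with equal products. This number is
$$\lesssim\sum_{|a|\le X}\tau(a)^2\sum_{\substack{|h|,|h'|\le X\\ p|h-h'}}\tau(h)^2\tau(h')^2\lessapprox X\sum_{\substack{|h|,|h'|\le X\\ p|h-h'}}\tau(h)^4\lessapprox\frac{X^3}{p}.$$
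\end{proof}

For $\omega\in\R$ and a reduced fraction $b/q$ we put
\begin{equation}\label{M}
M=2X^2|q\omega-b|+\frac{2q}{X}.
\end{equation}

\begin{lemma}\label{sup}
Assume that $1\le M\le K$ and that $p\in\cP$ divides $q$. Let $\kappa=(p,q/p)$. Then for every $v$
$$|S_{p,v}(\omega)|\lessapprox K\kappa\,\tau(q)\frac{X^2}{p}.$$
\end{lemma}

\begin{proof}
Write $q=pq_1$ and $\omega=b/q+\eta$. Then $q\le KX$ and $q|\eta|\le KX^{-2}$. For fixed $h,h'$ the variable $a$ runs through one class modulo $p$. The sum over $a$ is therefore $O(\min(X/p,\|phh'\omega\|^{-1}))$, where we use partial summation in the weighted case. It follows that
\begin{equation}\label{dyadic}
|S_{p,v}(\omega)|\lesssim\sum_\delta\delta^{-1}\sum_{|h|\le X,\ p\nmid h}Z(h,\delta).
\end{equation}
Here $\delta$ runs over the numbers $2^ip/X\le1$ with $i\ge0$, and $Z(h,\delta)$ counts the $|h'|\le X$ with $h'\equiv h\pmod p$ and $\|phh'\omega\|\le\delta$.

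For each such $h'$ there is an integer $t$ with
$$t\equiv hh'b\pmod{q_1},\qquad |t/q_1+phh'\eta|\le\delta.$$
In particular $|t|\le\delta q_1+K$. Fix $t$. Since $p\nmid h$, the two congruences on $h'$ confine it to at most one class modulo $q/(\kappa(h,q))$. The inequalities confine it to an interval of length $\lambda=\min(2X,2\delta/(p|h\eta|))$. Thus
$$Z(h,\delta)\lesssim(\delta q_1+K)\Big(1+\kappa(h,q)\frac{\lambda}{q}\Big).$$

We have $\delta q_1+K\lesssim K\delta X/p$ and $\delta q_1\lambda/q\le2\delta X/p$. We also have
$$\frac{\lambda}{q}\le\frac{8\delta X^2}{p|h|}.$$
If $q\ge X/4$, this holds because $\lambda/q\le8$ and $\delta\ge p/X$. If $q<X/4$, then $M\ge1$ forces $q|\eta|\ge1/(4X^2)$, and we use $\lambda\le2\delta/(p|h\eta|)$. Altogether
$$Z(h,\delta)\lesssim K\kappa\,\frac{\delta X^2}{p}\cdot\frac{(h,q)}{|h|}.$$
Insert this in \eqref{dyadic} and use $\sum_{0<|h|\le X}(h,q)/|h|\lessapprox\tau(q)$.
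\end{proof}

We will also use the classical large sieve in its dual form \cite{Mo}. If the points $\xi_l\in\T$ are $\Delta$-separated and $I$ is an interval of length $J$, then
\begin{equation}\label{LS}
\sum_{i\in I\cap\Z}\Big|\sum_lb_le(i\xi_l)\Big|^2\lesssim(J+\Delta^{-1})\sum_l|b_l|^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sieve}]
Following \cite{Ga}, we apply to $F=S_u$ the inequality
$$|F(\omega_0)|^2\lesssim X^3\int_{|\omega-\omega_0|\le X^{-3}}\big(|F|^2+X^{-6}|F'|^2\big),$$
which holds for every $C^1$ function. Up to a constant factor, $X^{-3}S_u'$ is the weighted version of $S_u$. It thus suffices to prove that, with or without the weights,
\begin{equation}\label{goal}
\int_0^1\sum_{(u,j)\in\Lambda(\omega)}|S_u(\omega)|^2\,d\omega\lessapprox\frac{X^4}{K},
\end{equation}
where
$$\Lambda(\omega)=\{(u,j)\in\Z^2:\ 1\le u\le2X^2,\ \ |\omega-j/u|\le X^{-3},\ \ u/(u,j)>X/K\}.$$

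\medskip
\emph{Step 1. The structure of $\Lambda(\omega)$.} By Dirichlet's theorem there is a reduced fraction $b/q$ with $q\le X^{3/2}$ and $|q\omega-b|\le X^{-3/2}$. Take the one with the least $q$. Define $M$ by \eqref{M} and put
$$J=\min\Big(\frac{2X^2}{q},\ \frac{4}{X|q\omega-b|}\Big).$$
Then
\begin{equation}\label{JM}
J\ge2X^{1/2}\ge P^2,\qquad JM\le12X.
\end{equation}

We sort the points of $\Lambda(\omega)$ by the value of $m=ub-jq$. Since $m=u(b-q\omega)+q(u\omega-j)$ and $|u\omega-j|\le2/X$, we have $|m|\le M$. Two points with the same $m$ differ by $i(q,b)$ for an integer $i$ with $|i|q\le2X^2$ and $|i||q\omega-b|\le4/X$. So for each $m$ the values of $u$ lie in a progression $u_m+qi$, with $i$ in an interval of length $J$. We extend the sum in \eqref{goal} to these full progressions.

At most $2M$ nonzero values of $m$ occur. If $m=0$ occurs, then $j/u=b/q$, so that $q>X/K$ and $J\le2XK$. By \eqref{JM} we conclude that
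\begin{equation}\label{total}
J\cdot\#\{\text{values of }m\text{ that occur}\}\lesssim XK.
\end{equation}
We split $S_u$ into the sum over $p\nmid q$ and the sum over $p|q$.

\medskip
\emph{Step 2. The primes not dividing $q$.} For such $p$ the function $i\mapsto S_{p,u_m+qi}(\omega)$ has period $p$, and $u_m+qi$ runs through all residues modulo $p$. Its mean is $p^{-1}\sum_vS_{p,v}$ and its mean square is $p^{-1}\sum_v|S_{p,v}|^2$. Expand it in the characters $e(il/p)$.

The nonzero frequencies $l/p$, $p\in\cP$, are $(2P)^{-2}$-separated. We apply \eqref{LS} to them, and Cauchy--Schwarz to the sum of the means. Since $J\ge P^2$ and $\sum_{p\in\cP}p^{-1}\lesssim1$, we obtain
$$\sum_i\Big|\sum_{p\nmid q}S_{p,u_m+qi}\Big|^2\lesssim J\sum_{p\in\cP}\frac1p\Big(\sum_v|S_{p,v}|^2+\Big|\sum_vS_{p,v}\Big|^2\Big).$$
By \eqref{total} and Lemma \ref{L2}, the contribution to \eqref{goal} is
$$\lessapprox XK\sum_{p\in\cP}\frac{X^3}{p^2}\lesssim\frac{X^4K}{P}.$$

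\medskip
\emph{Step 3. The primes dividing $q$.} There are $O(\log X)$ of them, so by Cauchy--Schwarz we may treat them separately. If $p|q$, then $u\equiv m\bar b\pmod p$, where $\bar b$ is the inverse of $b$. Since $S_{p,0}=0$, the value $m=0$ contributes nothing. We must therefore integrate
\begin{equation}\label{bad}
\sum_{p\in\cP,\ p|q}J\sum_{0<|m|\le M}|S_{p,m\bar b}(\omega)|^2,
\end{equation}
which vanishes when $M<1$.

Suppose that $M>K$. Each residue modulo $p$ occurs $O(1+M/p)$ times, and $J(1+M/p)\lesssim X/K$ by \eqref{JM}. By Lemma \ref{L2}, the integral of \eqref{bad} over these $\omega$ is
$$\lessapprox\frac XK\sum_{p\in\cP}\frac{X^3}{p}\lesssim\frac{X^4}{K}.$$

Suppose finally that $1\le M\le K$. By \eqref{JM}, the term of \eqref{bad} that corresponds to $p$ is $O(X\max_v|S_{p,v}(\omega)|^2)$. Here $q\le KX$, and the set of $\omega$ with a given $q$ has measure $O(KX^{-2})$. Distinguishing whether or not $p^2|q$, we find
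$$\sum_{q\le KX,\ p|q}(p,q/p)^2\tau(q)^2\lessapprox KX.$$
By Lemma \ref{sup}, the integral of \eqref{bad} over these $\omega$ is
$$\lessapprox\sum_{p\in\cP}X\cdot\frac{K}{X^2}\cdot\frac{K^2X^4}{p^2}\cdot KX\lesssim\frac{X^4K^4}{P}.$$

Since $P=K^5$, each of the three contributions is $\lessapprox X^4/K$.
\end{proof}

\section{Triples with a small prime factor}\label{s:energy}

We keep the notation $P,\cP,K$. Let $\Omega_P=\Omega_P(X)$ be the set of $(a,n)\in\Omega$ such that $n_1-n_2$ is divisible by a prime in $\cP$.

\begin{proposition}\label{energy}
For $2\le P\le X^{1/4}$ we have $\E(\Omega_P)\lessapprox X^6P^{-1/15}$.
\end{proposition}

\begin{proof}
Put $H=P^{2/15}$.

\medskip
\emph{Step 1. Removing degenerate pairs.} Let $D$ consist of the $(a,n)\in\Omega_P$ such that either $|u|\le X^2/H$, or some $p\in\cP$ divides both $h_1-h_2=n_1-n_2$ and $u$.

For fixed $a_2,h_1,h_2$, the first condition leaves $O(1+X^2/(H|h_1|))$ values of $a_1$. It therefore allows $\lessapprox X^4/H$ shapes. By \eqref{cong}, the second condition forces $p|a_3h_1$ as well as $p|h_1-h_2$. This allows $O(X^4/p^2)$ shapes for each $p$, and $O(X^4/P)$ in total. Thus $|D|\lessapprox X^5/H$, and Lemma \ref{crude} gives
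$$\E(D)\lessapprox X^6H^{-1/2}=X^6P^{-1/15}.$$
By the symmetry $a\mapsto-a$, it remains to consider the set $\Omega^+$ of elements of $\Omega_P\setminus D$ with $u>0$. From now on $X^2/H<u\le2X^2$.

\medskip
\emph{Step 2. A majorant.} Let $\rho(u,r)$ be the number of shapes of elements of $\Omega^+$ that have the given $u$ and satisfy $a_3h_1h_2\equiv r\pmod u$. Consider two elements of $\Omega^+$ with the same $u$ and $w$. By \eqref{ident} they have the same $r$. Moreover, once both shapes are known, the value of $n_3$ for the first element determines that for the second. Hence
\begin{equation}\label{rho}
\E(\Omega^+)\le X\sum_u\sum_{r\bmod u}\rho(u,r)^2.
\end{equation}

For each of our shapes there is $p\in\cP$ with $p|h_1-h_2$ and $p\nmid u$. Then $(a_3,h_1,h_2)\in\cT_{p,u}$ by \eqref{cong}, and this triple together with $u$ determines the shape. Therefore $\rho\le\sigma$, where
\begin{align*}
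\sigma(u,r)&=\sum_{p\in\cP}\#\{(a,h,h')\in\cT_{p,u}:\ ahh'\equiv r\ (\mathrm{mod}\ u)\}\\
&=\frac1u\sum_{j\bmod u}S_u(j/u)e(-jr/u).
\end{align*}
Write $\sigma=\sigma^\flat+\sigma^\sharp$, where $\sigma^\flat$ collects the $j$ with $u/(u,j)\le X/K$. From $\sum\rho^2\le\sum\rho\sigma$ and Cauchy--Schwarz we get
\begin{equation}\label{split}
\sum_{u,r}\rho^2\le2\sum_{u,r}\rho\,|\sigma^\flat|+\sum_{u,r}|\sigma^\sharp|^2.
\end{equation}
Parseval's identity modulo $u$ and Proposition \ref{sieve} show that
\begin{equation}\label{sharp}
\sum_{u,r}|\sigma^\sharp|^2\lessapprox\frac{H}{X^2}\cdot\frac{X^7}{K}=\frac{X^5H}{K}.
\end{equation}

\medskip
\emph{Step 3. The small denominators.} Group the fractions $j/u$ in $\sigma^\flat$ by their reduced denominator $q|u$. The Ramanujan sum of modulus $q$ at an integer $n$ is at most $\sum_{d|q,\ d|n}d$ in absolute value. Therefore
$$|\sigma^\flat(u,r)|\le\frac{\tau(u)}{u}\sum_{d|u,\ d\le X/K}d\,A_d,$$
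where
$$A_d=\sum_{p\in\cP}\#\{(a,h,h')\in\cT_{p,u}:\ ahh'\equiv r\ (\mathrm{mod}\ d)\}.$$

Only primes $p\nmid u$ contribute to $A_d$, and these do not divide $d$. For fixed $p,h,h'$ the number of admissible $a$ is thus $O(1+X(d,h)(d,h')/(pd))$. There are $O(X^2/p)$ pairs $(h,h')$. Also $\sum_{0<|h|\le X}(d,h)\lesssim X\tau(d)$, while for fixed $h$
$$\sum_{\substack{|h'|\le X\\ p|h'-h}}(d,h')\le\sum_{g|d}g\Big(\frac{2X}{gp}+1\Big)\lesssim\frac{X\tau(d)}{K}.$$
Here we used $d\le X/K$ and $p\ge K$. Consequently
$$A_d\lesssim\sum_{p\in\cP}\frac1p\Big(X^2+\frac{X^3\tau(d)^2}{dK}\Big)\lesssim\frac{X^3\tau(d)^2}{dK}.$$
It follows that $|\sigma^\flat(u,r)|\lesssim\tau(u)^4XH/K$. By Lemma \ref{div},
$$\sum_{u,r}\rho\,|\sigma^\flat|\lessapprox\frac{X^5H}{K}.$$
Together with \eqref{rho}, \eqref{split} and \eqref{sharp}, this gives $\E(\Omega^+)\lessapprox X^6H/K=X^6P^{-1/15}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

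We first prove \eqref{rate}, and then pass to almost everywhere convergence. We may assume that $N$ is large. Let $f$ be a Schwartz function and put
$$F_N(y)=\sum_{m\in\Z^2}f(N(y+m))=N^{-2}\sum_{a_1,a_2\in\Z}\widehat f\Big(\frac{a_1}N,\frac{a_2}N\Big)e(a_1y_1+a_2y_2).$$
For a set $\mathcal G$ of triples of distinct integers in $[1,N]$ define
$$\Delta(\mathcal G)=\frac1N\sum_{n\in\mathcal G}\Big(F_N(\theta_{n_1}-\theta_{n_3},\theta_{n_2}-\theta_{n_3})-N^{-2}\int f\Big).$$
If $\mathcal G$ consists of all such triples, this equals $R_3(f,N)-\int f+O(1/N)$. We estimate $\Delta(\mathcal G)$ in two ways.

First, for a fixed triple $n$ the map $(\alpha,\beta)\mapsto(\theta_{n_1}-\theta_{n_3},\theta_{n_2}-\theta_{n_3})$ is affine. Its linear part is an integer matrix with determinant $h_1h_2(n_1-n_2)\ne0$, so it preserves Lebesgue measure on $\T^2$. Since $\|F_N\|_{L^1(\T^2)}\le N^{-2}\|f\|_1$, we get for every $\mathcal G$
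\begin{equation}\label{first}
\|\Delta(\mathcal G)\|_{L^1(\T^2)}\lesssim N^{-3}|\mathcal G|.
\end{equation}

Second, let $2\le P\le N^{1/4}$, and assume that $n_1-n_2$ has a prime factor in $(P,2P]$ for each $n\in\mathcal G$. With $a_3=-a_1-a_2$ we have
$$\Delta(\mathcal G)=N^{-3}\sum_{a\ne0}\ \sum_{n\in\mathcal G}\widehat f\Big(\frac{a_1}N,\frac{a_2}N\Big)e\Big(\sum_ia_ic_{n_i}\Big)e(\alpha w+\beta u).$$
Let $X_l=2^lN$, and sort the vectors $a$ by the least $l\ge0$ with $\max|a_i|\le X_l$. The terms with a given $l$ are indexed by a subset of $\Omega_P(X_l)$, and their coefficients are $O(2^{-10l})$. Parseval's identity and Proposition \ref{energy} give
\begin{equation}\label{second}
\|\Delta(\mathcal G)\|_{L^2(\T^2)}\lesssim N^{-3}\sum_{l\ge0}2^{-10l}\,\E(\Omega_P(X_l))^{1/2}\lesssim P^{-1/30}(\log N)^{C_0},
\end{equation}
with an absolute constant $C_0$. The definitions of $\Omega$, $u$ and $w$ are symmetric in the three indices. So \eqref{second} also holds if the assumption is made on $n_1-n_3$ instead.

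Let $z$ be a power of two comparable to $(\log N)^{30(C_0+2)}$. Call a triple \emph{exceptional} if neither $n_1-n_2$ nor $n_1-n_3$ has a prime factor in $(z,N^{1/4}]$. The other triples can be partitioned into sets to which \eqref{second} applies, with two sets for each power of two $P\in[z,N^{1/4}]$. Their total contribution has $L^2$ norm
$$\lesssim z^{-1/30}(\log N)^{C_0}\lesssim(\log N)^{-2}.$$

To count the exceptional triples we use the standard upper bound sieve, see \cite[Theorem 2.2]{HR}. If $\varpi(\ell)\le\min(2,\ell-1)$ residue classes are removed for each prime $\ell\le Y^{1/4}$, then the number of integers that remain in $[1,Y]$ is
\begin{equation}\label{brun}
\lesssim Y\prod_{\ell\le Y^{1/4}}\Big(1-\frac{\varpi(\ell)}{\ell}\Big).
\end{equation}
Fix $n_1$ and remove its class modulo each prime in $(z,N^{1/4}]$. By Mertens' theorem this leaves $O(N\log z/\log N)$ choices for each of $n_2$ and $n_3$. So there are $O(N^3(\log\log N/\log N)^2)$ exceptional triples. Applying \eqref{first} to them completes the proof of \eqref{rate}.

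\medskip
Now let $N_j=\lfloor\exp(j^{2/3})\rfloor$. At $N=N_j$ the right hand side of \eqref{rate} is $O(j^{-4/3}\log^2j)$, which is summable. Hence for each $f$ we have $R_3(f,N_j)\to\int f$ almost everywhere. Apply this to a countable family of smooth compactly supported functions that approximate the indicators of rectangles from above and from below. We obtain a set of full measure on which $R_3(1_I,N_j)\to|I|$ for every rectangle $I$.

Fix $(\alpha,\beta)$ in this set and a rectangle $I$. Let $I^+$ be a rectangle whose interior contains the closure of $I$. Let $I^-$ be a closed rectangle, possibly empty, in the interior of $I$. Since $N_{j+1}/N_j\to1$, for large $j$ and $N_j\le N\le N_{j+1}$ we have $I^-/N_j\subset I/N\subset I^+/N_{j+1}$. Therefore
$$\frac{N_j}{N}R_3(1_{I^-},N_j)\le R_3(1_I,N)\le\frac{N_{j+1}}{N}R_3(1_{I^+},N_{j+1}).$$
Let $N\to\infty$ and then let $|I^\pm|\to|I|$. This finishes the proof. \qed

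\section{Proof of Theorem \ref{primes}}

Put $Y=p_N$, which is comparable to $N\log N$. We repeat the argument of Section \ref{s:proof}, with $n_1,n_2,n_3$ now running over the distinct primes up to $Y$.

Estimate \eqref{first} is unchanged. In \eqref{second} we take $X_l=2^lY$ and $P\le Y^{1/4}$. This costs a factor $(Y/N)^3\lesssim(\log N)^3$, which only increases $C_0$. We choose $z$ accordingly and define the exceptional triples by means of the primes in $(z,Y^{1/4}]$.

It remains to count these triples. Fix a prime $n_1\le Y$. In \eqref{brun} remove the class $0$ for every prime $\ell\le Y^{1/4}$, and also the class $n_1$ for every prime $\ell\in(z,Y^{1/4}]$. The two classes are different unless $\ell=n_1$. The number of choices for each of the primes $n_2$ and $n_3$ is thus
$$\lesssim Y^{1/4}+\frac{Y}{\log Y}\cdot\frac{\log z}{\log Y}\lesssim\frac{N\log\log N}{\log N}.$$
This gives \eqref{rate}, and almost everywhere convergence follows as before. \qed

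\end{document}
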